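# The measurement complexity of adaptive sparse recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many adaptive linear measurements are needed for $(1+\varepsilon)$-approximate $k$-sparse recovery in $\mathbb R^n$. For constant $\varepsilon$, the best previous bounds were $O(k\log\log(n/k))$ and $\Omega(k+\log\log n)$. Neither is tight. The complexity is $\Theta(k/\varepsilon)$, with no dependence on the dimension, once $k\ge(\log n)^{\gamma}$ for any fixed $\gamma>0$. For $2\le k\le\log\log n$ and constant $\varepsilon$, it is $\Theta(k\log\log n/\log^2k)$. We give matching bounds throughout the intermediate range, and also for finding all heavy coordinates.

## 1. Introduction

Malloy and Nowak [7] asked how far sequential measurement can remove the dependence on dimension in sparse recovery. For the *signal strength* required under independent noise, the answer is known: $\log n$ is replaced by the logarithm of the sparsity [2, 8, 9]. We answer the question for the *number of linear measurements*, in the standard model where the signal is an arbitrary vector.

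A randomized algorithm observes $\langle v_1,x\rangle,\dots,\langle v_m,x\rangle$ for an unknown $x\in\mathbb R^n$, choosing each $v_t$ from the earlier observations. Let $x_{-k}$ be $x$ with its $k$ largest entries in absolute value set to zero. Ties are always broken by index, $\|\cdot\|$ is the Euclidean norm, and $\log$ has base 2. The two standard guarantees are

$$\|\hat x-x\|\le(1+\varepsilon)\|x_{-k}\|\qquad\text{and}\qquad\|\hat x-x\|_\infty\le\|x_{-k}\|/\sqrt k .$$

Let $m_2(n,k,\varepsilon)$ and $m_\infty(n,k)$ be the least $m$ for which the respective guarantee can be met with probability $2/3$ for every $x$. The second guarantee requires finding every heavy coordinate, and is the analogue of exact support recovery in [7].

### Previous results

Non-adaptively, the first guarantee takes $\Theta(\varepsilon^{-1}k\log(n/k))$ measurements when $\varepsilon$ is not too small [4, 12]. Indyk, Price and Woodruff [5] proved $m_2=O(\varepsilon^{-1}k\log\log(\varepsilon n/k))$. Nakos, Shi, Woodruff and Zhang [11] proved

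$$m_2=O\big(k\log\log(n/k)+\varepsilon^{-1}k\log\log(1/\varepsilon)\big),\qquad m_\infty=O(k\log k+k\log\log n).$$

The best lower bound was $m_2=\Omega(k/\varepsilon+\log\log n)$. Its two terms are due to Arias-Castro, Candès and Davenport [1] and to Price and Woodruff [13]. Kamath and Price [6] obtained nearly matching bounds for a constant number of rounds and small $k$. The gap for unrestricted adaptivity remained open.

### New results

For real $k\ge1$ and $n\ge4$, define

$$\tau(k,n)=\min\big\{t\ge1:\ t\cdot\log(2k)\cdot\log(2\min\{k,t\})\ge\log\log n\big\}.$$

Writing $A=\log\log n/\log(2k)$, this gives $\tau(k,n)\asymp1+A/\log(2+\min\{k,A\})$. All constants below are absolute.

**Theorem 1.** For $k\ge1$, $0<\varepsilon\le1$ and $n\ge Ck/\varepsilon^2$,
$$m_2(n,k,\varepsilon)=\Theta\big(k/\varepsilon+k\,\tau(k,n)\big).$$

**Theorem 2.** For $k\ge1$ and $n\ge Ck^2$,
$$m_\infty(n,k)=\Theta\big(k\log(2k)+k\,\tau(k,n)\big).$$

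The upper bounds hold for all $n\ge4$, and the algorithm for Theorem 1 has $k$-sparse output. The lower bounds allow arbitrary output and any number of rounds. For constant $\varepsilon$, Theorem 1 has two notable consequences.

- $O(k)$ measurements suffice **if and only if** $\log(2k)=\Omega(\log\log n)$. In this range, not knowing the support costs only a constant factor.
- For $k\approx\log\log n$, the complexity is $\Theta(k^2/\log^2k)$. The previous lower bound was $\Omega(k)$.

As in [5, 11, 13], measurements are exact real numbers. We do not optimize the number of rounds or the constants, which are large.

### Ideas

The algorithm of [5] locates one coordinate by repeatedly shrinking a candidate set. Each step raises the signal-to-noise ratio, so the next step extracts more bits. We let searches at different stages share a measurement, at different orders of magnitude. This is superposition coding with successive cancellation [3].

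The obstacle is that each search has an unknown real amplitude. That amplitude must be known very precisely before the weaker searches can be read. We obtain it from the *next* step of the stronger search and cancel retroactively. The resulting delays grow geometrically, so $k$ searches can fill a pipeline with about $\log k$ tiers.

The lower bound shows that unknown amplitudes really do impose this cost. It combines a likelihood-ratio inequality with the fact that $w$ consecutive measurements have rank at most $w$.

We use three immediate properties of $\tau$:

- It is nonincreasing in $k$.
- $\tau(k,n)\le4\tau(k',n)$ whenever $k\ge\sqrt{k'}$.
- $\tau(k,n)\le1+\log\log n/\log(2k)$.

## 2. Many searches at once

The *top* of a nonempty index set $S$ is its index with the largest $|x_i|$. Let $S^\circ$ be $S$ without its top.

**Lemma 3.** Consider a random partition of $[n]$ in which any two indices share a cell with probability at most $p$. Let $\varphi_i$ be vectors with $\|\varphi_i\|^2\le B$. Let $s_i$ be independent uniform signs, independent of the partition and of the $\varphi_i$. Summing over cells,

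$$\mathbb E\sum_S\|x_{S^\circ}\|^4\le p\|x\|^4,\qquad \mathbb E\sum_S\Big\|\sum_{i\in S^\circ}s_ix_i\varphi_i\Big\|^4\le3B^2p\|x\|^4 .$$

*Proof.* Each $x_i^4$ with $i\in S^\circ$ is at most $x_i^2x_{\rm top}^2$. Hence $\|x_{S^\circ}\|^4\le\sum_{i\ne i'\in S}x_i^2x_{i'}^2$, which gives the first bound. The second follows from $\mathbb E\|\sum s_iw_i\|^4\le3(\sum\|w_i\|^2)^2$. ∎

Put $\Gamma=2^{220}$. Say that $i$ *dominates* $x$ if $x_i\neq0$ and $|x_i|\ge\Gamma\|x_{[n]\setminus\{i\}}\|$.

**Proposition 4.** Given arbitrary $x^1,\dots,x^K\in\mathbb R^n$, one can make $O(K\tau(K,n))$ adaptive linear measurements of their concatenation and output one index for each vector. If $i$ dominates $x^u$, then the $u$-th output is $i$ with probability at least $0.9$.

The rest of this section proves the proposition.

### 2.1 Packets

Set
$$T=10\big\lceil\sqrt{\min\{K,\tau(K,n)\}}\big\rceil,\qquad D_1=2^{20},\qquad T_\ell=\min\{T,D_\ell\},\qquad D_{\ell+1}=D_\ell^{T_\ell}.$$
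Each search passes through levels $1,\dots,\Lambda$, where $D_\Lambda\ge n$. We drop the superscript $u$ when the search is clear.

First measure $\langle g,x^u\rangle$ for a standard Gaussian vector $g$. Rescale $x^u$ by dividing by the absolute value of the result, leaving zero vectors unchanged. A nonzero vector now has norm distributed as $1/|N(0,1)|$, so
$$\Pr(\|x\|>\lambda)\le1/\lambda,\qquad\Pr(\|x\|<1/3)\le0.01.\tag{1}$$

Independently for each search and each index $i$, draw a sign $s_i$ and uniform words
$$h_\ell(i)\in\{0,1/D_\ell,\dots,1-1/D_\ell\}^{40T_\ell}.$$
Pad each word with zeros to length $40T$ and put $\varphi_\ell(i)=(1,h_\ell(i))$. Then $\|\varphi_\ell(i)\|^2\le41D_\ell$.

A *level-$\ell$ cell* is a class of indices having the same words $h_1,\dots,h_{\ell-1}$. For $\ell\ge2$, two indices share such a cell with probability at most $D_\ell^{-40}$.

At level $\ell$, search $u$ holds a candidate set $S(u,\ell)$, which is either a level-$\ell$ cell or empty. Initially $S(u,1)=[n]$. The *packet* of the pair $(u,\ell)$ is
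$$P(u,\ell)=\sum_{i\in S(u,\ell)}s_ix_i\varphi_\ell(i)=(P_0,P_1,\dots,P_{40T}).$$

### 2.2 Measuring and decoding

The pairs $(u,\ell)$ are partitioned into *frames* by the fixed schedule of §2.3. The pairs in a frame have distinct levels. Each frame uses $81T$ measurements, each a sum over pairs of that frame:

- for each residue $r$ modulo $T$, the sum of $D_\ell^7P_0(u,\ell)$ over $\ell\equiv r\pmod T$;
- for each parity and each $1\le b\le40T$, the sum of $D_\ell^7P_b(u,\ell)$ over $\ell$ of that parity.

Adjacent levels therefore never share a measurement.

To decode $(u,\ell)$, take the $40T+1$ measurements that contain its packet. Subtract the estimated contributions of the higher-level packets, as specified in (2) below, and divide by $D_\ell^7$. Call the result the *reading* $(\hat a,\hat y)\in\mathbb R\times\mathbb R^{40T}$. If $S(u,\ell)$ is empty, set the reading to zero instead.

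- If $|\hat a|<1/D_\ell$, put $\hat h=0$ and $S(u,\ell+1)=\emptyset$.
- Otherwise let $\hat h$ be the word nearest to $\hat y/\hat a$, and put $S(u,\ell+1)=\{i\in S(u,\ell):h_\ell(i)=\hat h\}$.

When decoding level $\ell$, the estimate used for a higher packet $P(u',\ell')$ is
$$\begin{cases}\hat a(u',\ell')\cdot\big(1,\hat h(u',\ell')\big)&\text{if }\ell+2\le\ell'<\ell+T\quad(\textit{near}),\\[2pt] \hat a(u',\ell'+1)\cdot\big(1,\hat h(u',\ell')\big)&\text{if }\ell'\ge\ell+T\quad(\textit{far}).\end{cases}\tag{2}$$

At the end, search $u$ outputs an element of $S(u,\Lambda+1)$, or any index if that set is empty.

### 2.3 The schedule

Let $q=\lceil\frac12\log(2K)\rceil$. Split the levels into segments of $Tq+1$ consecutive levels, and run the segments one after another.

Within a segment, index the levels by their *depth* $j=0,\dots,Tq$, where depth 0 is the highest level. Put $d_j=2^{\lceil j/T\rceil}$. Search $u$ is measured at depth $j$ at time $u+\sum_{j'>j}d_{j'}$. At each time, the pair of depth 0 forms a frame by itself, and all the other pairs form one frame.

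We claim that a pair of depth $j$ measured at time $t$ can be decoded from the frames at times before $t+d_j$. This is exactly when its search is next measured, so the claim shows that the algorithm is well defined.

The claim is clear for $j=0$. For $j\ge1$, decoding uses pairs of depth $1\le j'<j$ in the same frame, and these are ready by induction. For $j'\le j-T$ it also uses their successors. Such a successor is measured at time $t+d_{j'}$, so it is ready before
$$t+d_{j'}+d_{j'-1}\le t+2d_{j-T}=t+d_j .$$
This proves the claim.

A segment has at most $2K+T2^{q+1}=O(K)$ frames. Since $D_\ell\ge T$ for $\ell\ge T$, we have $D_\Lambda\ge n$ once $\Lambda\ge T+\lceil\log\log n/\log T\rceil$. So $O(1+\log\log n/(Tq\log T))$ segments suffice. The number of measurements is
$$O\Big(KT+\frac{K\log\log n}{q\log T}\Big)=O(K\tau(K,n)),$$
by the definition of $\tau$.

### 2.4 Correctness

Call $(u,\ell)$ *quiet* if both of the following hold.

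**(Q1)** Every level-$\ell$ cell $S$ of search $u$ satisfies $\big\|\sum_{i\in S^\circ}s_ix_i\varphi_\ell(i)\big\|\le D_\ell^{-8}$.

**(Q2)** Summing over the pairs $(u',\ell')$ of the same frame with $\ell'<\ell$,
$$\sum_{(u',\ell')}D_{\ell'}^7\max_S\Big\|\sum_{i\in S}s_ix_i\varphi_{\ell'}(i)\Big\|\le D_\ell^3 .$$
Here each term uses the vector, signs, words and level-$\ell'$ cells of search $u'$.

These conditions concern all cells, so they do not depend on the algorithm's decisions.

Define *clean* pairs by downward recursion on the level. The pair $(u,\ell)$ is clean if it is quiet and, for every $(u',\ell')$ in its frame with $\ell'\ge\ell+2$, the three pairs $(u',\ell'-1)$, $(u',\ell')$ and $(u',\ell'+1)$ are clean.

**Most pairs are clean.** For $\ell\ge2$, (1), Lemma 3 and Markov's inequality show that (Q1) fails with probability at most
$$D_\ell^{-1}+3(41D_\ell)^2D_\ell^{-40}D_\ell^4D_\ell^{32}\le2/D_\ell .$$
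For $\ell=1$ and a dominated vector, a second moment bound gives $D_1^{-1}+41D_1^{19}/\Gamma^2\le2/D_1$.

For (Q2), all the vectors involved have norm at most $D_\ell$, except with probability $(\ell-1)/D_\ell$. Given this, the left side has expectation at most $D_\ell\sum_{\ell'<\ell}D_{\ell'}^7\sqrt{41D_{\ell'}}\le D_\ell^2$. So (Q2) fails with probability at most $\ell/D_\ell$.

Each higher level appears at most three times in the definition of a clean pair. Downward induction now gives
$$\Pr\big((u,\ell)\text{ is not clean}\big)\le\frac{\ell+2}{D_\ell}+3\sum_{\ell'>\ell}D_{\ell'}^{-1/2}\le D_\ell^{-1/2}.\tag{3}$$
This holds for every search when $\ell\ge2$, and for dominated vectors when $\ell=1$.

**Clean pairs are read accurately.** Let $i$ be the top of $S(u,\ell)$, and put $a(u,\ell)=s_ix_i$ and $h(u,\ell)=h_\ell(i)$. Both are zero if the set is empty. Let $Z(u,\ell)$ be the sum of $D_{\ell'}^7\|P(u',\ell')\|_\infty$ over the pairs of the same frame with $\ell'<\ell$ and $\ell'\equiv\ell\pmod T$. We claim that every clean pair satisfies
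$$D_\ell^7|\hat a-a|\le2/D_\ell+Z(u,\ell),\qquad\|(\hat a,\hat y)-a\cdot(1,h)\|_\infty\le D_\ell^{-3}.\tag{4}$$

First note a consequence of (4).

> $(*)$ If (4) holds and $|\hat a|\ge1/D_\ell$, then $\|\hat y/\hat a-h\|_\infty\le2D_\ell^{-2}$, so $\hat h=h$. The top index is therefore retained, and $a(u,\ell+1)=a(u,\ell)$ has absolute value at least $2/D_{\ell+1}$.

We prove (4) by downward induction on the level. It is trivial for an empty candidate set. Otherwise, consider a pair $(u',\ell')$ in the same frame with $\ell'\ge\ell+2$.

If $S(u',\ell')$ is empty, then its packet and both estimates in (2) vanish. If it is nonempty, then search $u'$ passed the threshold test at level $\ell'-1$. By $(*)$, $|a(u',\ell')|\ge2/D_{\ell'}$, so it also passes at level $\ell'$. By $(*)$ again, its word is decoded correctly and its amplitude is unchanged at level $\ell'+1$.

Now apply (Q1) to $(u',\ell')$, and (4) to $(u',\ell')$ and $(u',\ell'+1)$. The error in each coordinate of (2), multiplied by $D_{\ell'}^7$, is at most
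$$3/D_{\ell'}+Z(u',\ell')\quad\text{(near)},\qquad\qquad2/D_{\ell'}\quad\text{(far)}.$$

The measurement containing $P_0(u,\ell)$ involves no near pair. Hence
$$D_\ell^7|\hat a-a|\le1/D_\ell+\sum_{\ell'>\ell}2/D_{\ell'}+Z(u,\ell),$$
which gives the first inequality of (4).

The sums $Z(u',\ell')$ for near pairs involve only levels below $\ell$, and they lie in distinct residue classes. By (Q2) their total is at most $D_\ell^3$. The direct contribution of the lower levels is also at most $D_\ell^3$. Every coordinate of the reading therefore has error at most $(1+2D_\ell^3)/D_\ell^7\le D_\ell^{-3}$. This proves (4).

Finally, suppose that $i$ dominates $x^u$, that $\|x^u\|\ge1/3$, and that all pairs $(u,\ell)$ are clean. Then $|x_i|\ge2/D_1$, so by (4) and $(*)$ the index $i$ is retained at every level. Some other index shares all its words with probability at most $nD_{\Lambda+1}^{-40}$. By (1) and (3), the total failure probability is below $0.1$. This proves Proposition 4. ∎

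## 3. The upper bounds

The reductions in this section adapt the hashing and iteration arguments of [4, 5].

**Lemma 5.** For real $K\ge1$, $O(K\tau(K,n))$ measurements produce $O(K)$ indices together with their exact values. If $|B|\le K$ and $x_i^2>\|x_{B^c}\|^2/K$, then $i$ is among them with probability at least $3/4$.

*Proof.* Hash the indices uniformly into $\lceil20\Gamma^2K\rceil$ buckets. Apply Proposition 4 to the restrictions of $x$ to the buckets, and read each returned coordinate.

The bucket of $i$ contains another member of $B$ with probability at most $1/20$. Its other entries outside $B$ have energy above $x_i^2/\Gamma^2$ with probability at most $1/20$. So $i$ is returned with probability at least $0.9^2$. ∎

**Lemma 6.** For $0<\varepsilon\le1$, $O(\varepsilon^{-1}k\,\tau(k/\varepsilon,n))$ measurements produce a set $J$ and the values $x_J$ with the following property. For any fixed $H$ with $|H|\le k$, with probability at least $11/12$,
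$$\|x_{H\setminus J}\|^2\le2\varepsilon\|x_{H^c}\|^2 .$$
In particular, keeping the $k$ largest entries of $x_J$ gives $\|x-\hat x\|^2\le(1+2\varepsilon)\|x_{-k}\|^2$ with that probability.

*Proof.* Put $K=k/\varepsilon$ and $E=\|x_{H^c}\|^2$. In phase $r=0,\dots,\lfloor\log_4k\rfloor$, set the entries already found to zero and run Lemma 5 independently $r+3$ times with parameter $K_r=3K/2^r$. Since $K_r\ge\sqrt K$, the total cost is $O(K\tau(K,n))$.

Let $B_r$ consist of the $i\in H$ with $x_i^2>2^rE/K$ that have not been found before phase $r$. Call phase $r$ successful if it misses at most $k/4^{r+1}$ of them.

Suppose all earlier phases succeeded. Then $|B_r|\le k/4^r\le K_r$, and the unfound entries of $H\setminus B_r$ have total energy at most
$$\frac EK\Big(k+\sum_{r'\ge0}2^{r'+1}\frac{k}{4^{r'+1}}\Big)=2\varepsilon E.\tag{5}$$
The remaining energy outside $B_r$ is thus at most $3E$, so Lemma 5 applies to every member of $B_r$. Each is missed with probability at most $4^{-r-3}$. By Markov's inequality, the phase fails with probability at most $4^{-r-2}$.

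These probabilities sum to at most $1/12$. A successful last phase misses nothing, and then (5) bounds $\|x_{H\setminus J}\|^2$. ∎

**Dimension reduction.** Let $H$ be the set of the $k$ largest entries, let $E=\|x_{-k}\|^2$, and let $0<\delta\le1/k$. Hash $[n]$ uniformly into $M=\lceil C\delta^{-4}\rceil$ buckets $S_b$. With random signs $s_i$, put
$$z_b=\sum_{i\in S_b}s_ix_i,\qquad\alpha_b=\|x_{S_b}\|_\infty .$$
A linear measurement of $z$ is a linear measurement of $x$. Let $H'$ be the set of buckets meeting $H$. For large $C$, with probability at least $0.95$, the set $H$ is hashed injectively and
$$\|z_{H'^c}\|^2\le100E,\qquad\|x_{S_b^\circ}\|\le\delta\sqrt E,\qquad\big||z_b|-\alpha_b\big|\le\delta\sqrt E\quad\text{for all }b.\tag{6}$$

Indeed, a collision within $H$ has probability at most $k^2/M$, and $\mathbb E\|z_{H'^c}\|^2\le E$. The entries outside $H$ contribute expected energy at most $kE/M$ to the buckets in $H'$, both before and after signed summation. For the other buckets, apply Lemma 3 to $x_{H^c}$. Markov's inequality then gives (6).

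**Upper bound in Theorem 1.** Take $\delta=\varepsilon/k$ and apply Lemma 6 to $z$ and the set $H'$. This costs $O(k/\varepsilon)$ measurements, because $\tau(k/\varepsilon,M)=O(1)$. Let $J'$ index the $k$ largest entries of $z_J$, or all of them if $|J|<k$. By (6),
$$\sum_{b\in H'\setminus J}\alpha_b^2\le400\varepsilon E+2k\delta^2E\le402\varepsilon E .$$

Each $b\in(H'\cap J)\setminus J'$ can be paired with a distinct $b'\in J'\setminus H'$. We have $|z_{b'}|\ge|z_b|$ and $\alpha_{b'}\le\sqrt E$, so $\alpha_b^2\le\alpha_{b'}^2+8\delta E$. Hence $\sum_{b\in J'}\alpha_b^2\ge\|x_H\|^2-410\varepsilon E$.

Let $x'$ be the restriction of $x$ to the buckets in $J'$. Then
$$\|x-x'\|^2\le(1+410\varepsilon)E,\qquad\|x'_{-k}\|^2\le k\delta^2E\le\varepsilon E .$$
Apply Lemma 6 to $x'$ with accuracy parameter 1, at cost $O(k\tau(k,n))$. It returns a $k$-sparse restriction $\hat x$ of $x'$ with $\|x-\hat x\|^2\le(1+413\varepsilon)E$. The success probability is at least $0.95-2/12>2/3$. Rescale $\varepsilon$. ∎

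**Upper bound in Theorem 2.** Take $\delta=1/(50k)$, and call a bucket *large* if $z_b^2>E/(4k)$. By (6), there are at most $401k$ large buckets, and they contain every $i$ with $x_i^2>E/k$.

Run Lemma 5 on $z$ with $K=400k$, repeating $O(\log 2k)$ times at cost $O(k)$ each. With probability $0.99$ this finds every large bucket. Restrict $x$ to the $401k$ buckets found with largest $|z_b|$, obtaining $x'$. Then $\|x-x'\|_\infty^2\le E/k$.

Apply Lemma 6 to $x'$ with sparsity $401k$ and accuracy parameter 1. It returns a restriction $\hat x$ of $x'$ with $\|x'-\hat x\|^2\le3\cdot401k\delta^2E\le E/k$. The two errors have disjoint supports, and the total failure probability is below $1/3$. ∎

## 4. The main lower bound

**Proposition 7.** Let $n\ge4k$. If $m_0$ measurements achieve either guarantee, with $\varepsilon\le1$, then $m_0+k=\Omega(k\tau(k,n))$.

In all lower bounds we may take the queries $v_t$ to be orthonormal, by Gram–Schmidt. If $w$ is a standard Gaussian vector, the values $\langle v_t,w\rangle$ are then independent standard Gaussians, even though the queries are adaptive.

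### 4.1 The hard distribution

We use spikes in Gaussian noise, as in [6, 13], but give the spikes *Gaussian amplitudes*.

Take $k$ blocks of $N=\lfloor n/k\rfloor$ coordinates, and ignore the remaining coordinates. Put $\mu^2=C_0N$ with $C_0=10^{10}$. Let $x=\theta+w$, where $w$ is standard Gaussian. In block $j$, the vector $\theta$ has a single nonzero entry $\mu a_j$, with $a_j\sim N(0,1)$, at a uniform position $i_j$. All these variables are independent. Fix the algorithm's coins so that it succeeds with probability at least $2/3$ on this distribution.

Let $e_j$ be the largest entry of $|\hat x-\theta|$ in block $j$. Since $\|x_{-k}\|\le\|w\|$, either guarantee implies $\sum_je_j^2\le9\|w\|^2$. With probability at least $0.98$, we have $\|w\|^2\le100kN$ and at most $k/4$ of the $|a_j|$ are below $1/400$. The largest entry of $|\hat x|$ in block $j$ is at $i_j$ whenever $e_j<\mu|a_j|/2$. So with probability at least $0.6$, this rule finds at least $k/2$ of the positions.

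Append $k$ queries reading the guessed positions. Pad so that the total number $m=O(m_0+k)$ exceeds a large absolute constant. We may assume $m\le kN$, since $\tau(k,n)=O(N)$. After orthonormalization, the observations are
$$y=Ua+\xi,\qquad U_{tj}=\mu\,v_t(i_j),$$
where $\xi\in\mathbb R^m$ is standard Gaussian and independent of $\theta$.

Write $u_j^t\in\mathbb R^t$ for the first $t$ entries of column $j$ of $U$. If $i_j$ was guessed correctly, then its coordinate vector lies in the span of the queries, so $\|u_j^m\|=\mu$. Thus, **with probability at least $0.6$, at least $k/2$ columns of $U$ have norm $\mu$.** We show that columns cannot grow this large too quickly.

### 4.2 An information inequality

A *schedule* is a vector $s\in\{0,\dots,m-1\}^k$. Column $j$ is *hidden* at the times $t\le s_j$ and *revealed* afterwards. For $z\in\mathbb R^t$, define
$$\|z\|_{(t)}^2=z^\top\Big(I+\sum_{j:\,s_j<t}u_j^t(u_j^t)^\top\Big)^{-1}z,\qquad\nu_t=\max_{j:\,s_j\ge t}\|u_j^t\|_{(t)},$$
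where an empty maximum is zero. Note that $\|z\|_{(t)}\le\|z\|$, and that $\|u_j^t\|_{(t)}\le1$ for every revealed column.

The next lemma says that a hidden column can become large only after hidden columns have stood out from the revealed ones.

**Lemma 8.** With probability at least $0.98$, simultaneously for all schedules,
$$\sum_{j=1}^k\ln^+\|u_j^{s_j+1}\|\le\sum_{t=1}^m\ln(1+\nu_t)+C_1m\ln m,\tag{7}$$
where $\ln^+=\max\{\ln,0\}$.

*Proof.* Fix a schedule. Let $\mathbf i=(i_1,\dots,i_k)$, and let $p$ be the true joint density of $(\mathbf i,y)$. The first $t$ rows of $U$ are functions of $(\mathbf i,y_{<t})$. Let $g$ be the inverse matrix in the definition of $\|\cdot\|_{(t)}$, and put
$$\zeta_t=(g\,y_{\le t})_t/\sqrt{g_{tt}} .$$
Given $(\mathbf i,y_{<t})$, this is an affine function of $y_t$ with slope $\sqrt{g_{tt}}$.

Define a second law $q$ as follows. The positions $\mathbf i$ are uniform, and $y_t$ has the conditional Cauchy density $\sqrt{g_{tt}}/(\pi(1+\zeta_t^2))$. This density depends on $\mathbf i$ only through the revealed positions. Hence, under $q$, the position $i_j$ is independent of the pair consisting of $y_{\le s_j}$ and the other positions.

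The variable $X_j=1+\|u_j^{s_j+1}\|^2$ is a function of $(i_j,y_{\le s_j})$. Since the queries are unit vectors, its average over $i_j$ is at most $1+C_0m$. Integrating out the factors in decreasing order of $s_j$ gives
$$\mathbb E_p\Big[\frac qp\prod_jX_j\Big]=\mathbb E_q\prod_jX_j\le(1+C_0m)^k .$$
By Markov's inequality and a union bound, with probability at least $0.99$ all $m^k$ schedules satisfy
$$\prod_jX_j\le100\,m^k(1+C_0m)^k\,\frac pq.\tag{8}$$

It remains to bound $p/q$. Given $(\mathbf i,y_{<t})$, the likelihood of $a$ is the same as for a fixed design matrix with the realized rows. So under $p$, the conditional law of $y_t$ is Gaussian with variance
$$1\Big/\Big[\Big(I+\sum_{j=1}^ku_j^t(u_j^t)^\top\Big)^{-1}\Big]_{tt}\ \ge\ 1/g_{tt}.$$
Its density is at most $\sqrt{g_{tt}/2\pi}$, and therefore $p/q\le\prod_t2(1+\zeta_t^2)$.

By the Cauchy–Schwarz and triangle inequalities,
$$|\zeta_t|\le\|y_{\le t}\|_{(t)}\le(\|\xi\|+\|a\|_1)(1+\nu_t).$$
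With probability at least $0.99$ we have $\|\xi\|+\|a\|_1\le200m$, and this event does not depend on the schedule. Substitute into (8), take logarithms, and use $k\le m$. ∎

Because (7) holds for all schedules at once, we may choose schedules after seeing $U$. The rest of the argument concerns one fixed matrix.

### 4.3 The growth of columns

**Lemma 9.** Let $U$ be an $m\times k$ matrix satisfying (7) for all schedules, where $m\ge k$ and $m$ exceeds a large absolute constant. Put
$$G=2000\min\{k,m/k\},\qquad\beta_\ell=m^4G^\ell .$$
Suppose that $\Lambda\ge4$ is an integer and that a set $F$ of at least $k/2$ columns have norm greater than $e^{\beta_\Lambda}$. Then $\Lambda\le544\,(m/k)\log(2k)$.

*Proof.* We count the passages of columns through the thresholds $e^{\beta_\ell}$. Some passages will be bounded by a rank argument, and the rest by (7). For $j\in F$ and $0\le\ell\le\Lambda$, put
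$$t_j(\ell)=\min\{t\ge0:\|u_j^{t+1}\|>e^{\beta_\ell}\},\qquad\lambda_j(t)=\max\{\ell:t_j(\ell)\le t\},$$
with $\lambda_j(t)=-1$ if there is no such $\ell$. In particular, $\|u_j^t\|\le e^{\beta_\ell}$ for $t\le t_j(\ell)$.

**Step 1: passages and windows.** A *passage* is a pair $(j,\ell)$ with $j\in F$ and $0\le\ell\le\Lambda-2$. Its duration is $\Delta=t_j(\ell+2)-t_j(\ell)$. The durations for one column sum to at most $2m$. Discard the passages with $\Delta>k$; there are at most $2m/k$ of them per column.

Give each remaining passage a *window* $W=(p,r)$, consisting of rows $p+1,\dots,r$.

- If $\Delta=0$, take $p=r=t_j(\ell)$.
- Otherwise let $2^h$ be the least power of two with $2^h\ge\Delta$. Let $p$ be the largest multiple of $2^h$ with $p\le t_j(\ell)$, and let $r=\min\{p+2^{h+1},m-1\}$.

In both cases $p\le t_j(\ell)$, $r\ge t_j(\ell+2)$ and $r-p\le4\Delta$. We say that the passage *lands* at level $\lambda_j(r)$, which is at least $\ell+2$.

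For each $h$, a row lies in at most two windows. The distinct windows therefore have total length at most $4m\log(2k)$. Moreover, a nonempty window is assigned to at most 8 passages of any one column. Indeed, each of these passages lasts at least a quarter of the window, and together they cover each row at most twice.

**Step 2: marks.** Call a level $b\in\{0,\dots,\Lambda\}$ *calm* for $j$ if, for every integer $d\ge1$, at most $8d$ passages of $j$ land in $(b,b+d]$.

At most $\Lambda/8$ levels are not calm. This is the usual rising-sun argument. Take the least level $b$ that is not calm, together with a witness $d$, and repeat among the levels at least $b+d$. The resulting intervals $(b,b+d]$ are disjoint and each receives more than $8d$ landings. The intervals $[b,b+d)$ cover all levels that are not calm.

It follows that column $j$ has at least $\Lambda-1-\Lambda/4-2m/k\ge\Lambda/2-2m/k$ remaining passages $(j,\ell)$ for which both $\ell$ and $\ell+1$ are calm. At least half of them land at levels of one parity. Call those passages *selected*, and call the calm levels of the opposite parity the *marks* of $j$. In total,
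$$\#\text{selected}\ge k\Lambda/8-m.\tag{9}$$

Attach each selected passage $(j,\ell)$ to the largest mark $b$ below its landing level. One of $\ell$ and $\ell+1$ is a mark, so $b\ge\ell$.

**Step 3: the rank bound.** We will choose numbers $\rho_i\in[0,m^4]$. For a window $W=(p,r)$ and $i\in F$, put
$$\omega_i(W)=e^{\rho_i}\max\Big(\{1,\|u_i^p\|\}\cup\{e^{\beta_b}:b\text{ is a mark of }i,\ b\le\lambda_i(r)\}\Big).$$
Let $w_i$ be the part of column $i$ inside $W$, divided by $\omega_i(W)$. Let $B(W)\subseteq F$ index a basis of maximum volume for the span of these vectors. Then $|B(W)|\le r-p$. For $j\notin B(W)$, write $w_j=\sum_{i\in B(W)}c_{ji}w_i$.

We can choose $\rho$ so that all these coefficients satisfy $|c_{ji}|\le1/(2k)$. The argument is that of the isolation lemma [10]. Draw the $\rho_i$ independently and uniformly from $[0,m^4]$. Fix $W$, $j$, and every $\rho_i$ with $i\neq j$. The largest volume of a basis containing $j$ is proportional to $e^{-\rho_j}$. The largest volume of a basis omitting $j$ does not depend on $\rho_j$. If both kinds of basis exist, these two volumes are within a factor $2k$ of each other with probability at most $2\ln(2k)/m^4$.

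There are at most $4km\log(2k)$ pairs $(W,j)$ with $W$ nonempty, so some $\rho$ avoids all these events. Fix it. For $j\notin B(W)$, every basis containing $j$ then has volume at most $1/(2k)$ times that of $B(W)$. Exchanging $i$ for $j$ multiplies the volume by $|c_{ji}|$, which proves the bound on the coefficients.

Since $\|u_i^p\|\le\omega_i(W)$ for every $i$, we obtain
$$\Big\|\frac{u_j^r}{\omega_j(W)}-\sum_{i\in B(W)}c_{ji}\frac{u_i^r}{\omega_i(W)}\Big\|\le\frac32,\qquad\sum_i|c_{ji}|\le\frac12\qquad(j\in F\setminus B(W)).\tag{10}$$
This also holds for an empty window, where $B(W)=\emptyset$.

Call a selected passage $(j,\ell)$ with window $W$ *paid* if $j\in B(W)$, and *unpaid* otherwise. By Step 1,
$$\#\text{paid}\le8\sum_W|B(W)|\le32m\log(2k).\tag{11}$$

**Step 4: one schedule for each level.** Fix $0\le b<\Lambda$. Let $H_b$ be the set of columns having an unpaid passage attached to $b$. For each $j\in H_b$, choose such a passage with the highest landing level, and write that level as $b+d(j,b)$. Since $b$ is calm for $j$,
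$$\#\text{unpaid}\le8\sum_b\sum_{j\in H_b}d(j,b).\tag{12}$$

Define a schedule by letting $s_j$ be the right end of the chosen passage's window for $j\in H_b$, and $s_j=0$ for all other columns. The left side of (7) is then at least $\beta_b\sum_{j\in H_b}G^{d(j,b)}$.

To bound the right side, fix $t\ge1$ and let $A_{b,t}$ be the set of hidden columns. If this set is nonempty, put
$$M=\max_{j\in A_{b,t}}\|u_j^t\|_{(t)}\,e^{-\rho_j-\beta_b}.$$
Let $j$ attain the maximum, and let $W=(p,r)$ be its chosen window, so that $r\ge t$. The largest mark of $j$ not exceeding $\lambda_j(r)$ is $b$, and $\|u_j^p\|\le e^{\beta_b}$. Hence $\omega_j(W)=e^{\rho_j+\beta_b}$.

For $i\in B(W)$, we bound $\|u_i^t\|_{(t)}/\omega_i(W)$ in three cases.

- If $i$ is revealed, it is at most $1$.
- If $i$ is hidden and $\lambda_i(r)\ge b$, it is at most $M$. Indeed, $b$ is a mark of $i$, so $\omega_i(W)\ge e^{\rho_i+\beta_b}$.
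- If $i$ is hidden and $\lambda_i(r)<b$, it is at most $\|u_i^r\|\le e^{\beta_b}$.

Restrict (10) to the first $t$ rows and apply the norm $\|\cdot\|_{(t)}$. This gives $M\le\frac32+\frac12(M+e^{\beta_b})$, that is, $M\le3+e^{\beta_b}$. Since every $\rho_i\le\beta_b$, it follows that $\ln(1+\nu_t)\le4\beta_b$.

A hidden column with $\lambda_j(t)<b$ also satisfies $\|u_j^t\|\le e^{\beta_{\lambda_j(t)+1}}$. Combining the two bounds,
$$\frac{\ln(1+\nu_t)}{\beta_b}\le4\max_{j\in A_{b,t}}\min\{1,G^{\lambda_j(t)+1-b}\}.\tag{13}$$

**Step 5: summing over levels.** For fixed $t$, the sum over $b$ of the right side of (13) is at most $4\Lambda$.

It is also at most $12k$. To see this, fix $j$. The terms $G^{\lambda_j(t)+1-b}$ with $b>\lambda_j(t)$ sum to at most 2. If instead $b\le\lambda_j(t)$ and $j\in A_{b,t}$, then $b$ is the largest mark of $j$ not exceeding $\lambda_j(s_j)$, and $\lambda_j(s_j)\ge\lambda_j(t)$. So $b$ is the largest mark not exceeding $\lambda_j(t)$, and there is at most one such $b$.

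Apply (7) to each of our schedules, divide by $\beta_b$, and sum over $b$:
$$\sum_b\sum_{j\in H_b}G^{d(j,b)}\le12m\min\{k,\Lambda\}+\frac{2C_1m\ln m}{m^4}\le13m\min\{k,\Lambda\}.$$
Since $G^d\ge Gd$ for integers $d\ge1$, (12) and the definition of $G$ give
$$\#\text{unpaid}\le\frac{104\,m\min\{k,\Lambda\}}G\le m+\frac{k\Lambda}{16}.$$
Together with (9) and (11), this yields $k\Lambda/16\le34m\log(2k)$. ∎

**Proof of Proposition 7.** With positive probability, $U$ satisfies (7) for all schedules and has at least $k/2$ columns of norm $\mu$. Fix such a $U$ and put $t=m/k$. By Lemma 9, $\ln\mu\le\beta_\Lambda$ for $\Lambda=\lfloor544\,t\log(2k)\rfloor+1$. Since $n\le2k\mu^2$ and $\log m=O(t\log2k)$, we obtain
$$\log\log n=O\big(t\cdot\log(2k)\cdot\log(2\min\{k,t\})\big).$$
Hence $\tau(k,n)=O(t)$. ∎

## 5. The remaining lower-bound terms

It remains to show $m_2=\Omega(k/\varepsilon)$ and $m_\infty=\Omega(k\log2k)$. These bounds also absorb the additive $k$ in Proposition 7. They are versions of the bounds in [1] and in [2, 8], respectively. We include proofs for our model and ranges of $n$.

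Let $P_S$ be the law of the coins and observations of an algorithm making $m\le n$ queries to $x=\mu\mathbf 1_S+w$, where $w\sim N(0,I_n)$. Put $\hat S=\{i:\hat x_i>\mu/2\}$.

Choose a uniform set $S$ of size $k-1$ and a uniform $i\notin S$, and let $S'=S\cup\{i\}$. Equivalently, $S'$ is a uniform $k$-set and $i$ is uniform in it. The chain rule gives $\mathrm{KL}(P_S\|P_{S'})=\frac{\mu^2}2\mathbb E_{P_S}\sum_tv_t(i)^2$. For $n\ge2k$, averaging yields
$$\mathbb E_{S,i}\,\mathrm{KL}(P_S\|P_{S'})\le\mu^2m/n.\tag{14}$$

**The term $k/\varepsilon$.** Suppose $m\le k/\varepsilon$, so that $m+1\le2\varepsilon n$. Let $\theta=\mu\mathbf 1_{S'}$. Let $X$ be the norm of the projection of $w$ onto the span of the queries and $\hat x-\theta$. Treating $\hat x-\theta$ as one more adaptive query shows that $\mathbb EX^2\le m+1$. Success implies
$$\|\hat x-\theta\|^2\le2X\|\hat x-\theta\|+3\varepsilon\|w\|^2 .$$
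So $\|\hat x-\theta\|^2\le C_2\varepsilon n$ with probability at least $0.6$. Take $\mu^2=8C_2\varepsilon n/k$. On this event $|\hat S\triangle S'|\le k/2$.

The event "$i\in\hat S$ and $|\hat S|\le2k$" therefore has average probability at least $0.3$ under $P_{S'}$. Under $P_S$, its average probability is at most $2k/(n-k+1)\le0.1$. Pinsker's inequality and (14) give $\mu^2m/n\ge0.08$, that is, $m=\Omega(k/\varepsilon)$.

**The term $k\log(2k)$.** Take $\mu=10\sqrt{n/k}$. For $n\ge Ck^2$, with probability at least $0.9$ we have $\|w\|\le2\sqrt n$ and $\|w\|_\infty\le2\sqrt{n/k}$. The $\ell_\infty$ guarantee then implies $\hat S=S$, so $P_S(\hat S=S)\ge1/2$. By data processing,
$$P_{S'}(\hat S=S)\ge\tfrac14\exp\big(-2\,\mathrm{KL}(P_S\|P_{S'})\big).$$

For fixed $S'$, the $k$ events $\{\hat S=S'\setminus\{i\}\}$ are disjoint, so the left side has average at most $1/k$. Jensen's inequality and (14) give $1/k\ge\frac14e^{-200m/k}$. Together with the trivial bound $m\ge1$, this is $m=\Omega(k\log2k)$.

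This completes the proofs of Theorems 1 and 2. ∎
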